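\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\E}{\mathbf E}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}

\title{Automorphism groups of free groups of large rank\\ are not virtually orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

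\begin{document}
\maketitle

\begin{abstract}
Thurston's construction puts left orderings on braid groups and on mapping class groups of surfaces with one boundary component. These are groups of automorphisms of a free group $F_n$. We prove that for all sufficiently large $n$, no subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ has a left ordering. More precisely, every orientation preserving action of such a subgroup on the line is trivial, and every action on the circle has finite image. The actions are only assumed to be continuous.

\medskip\noindent
{\bf Keywords:} automorphism group of a free group, orderable group, group action on the circle

\noindent
{\bf AMS classification:} 20F28, 20F60; 37E10, 57M60
\end{abstract}

This paper is about the group $\Aut(F_n)$ of automorphisms of a free group, and its quotient $\Out(F_n)$ by the inner automorphisms. Several important subgroups of $\Aut(F_n)$ are left-orderable. For the braid group this is Dehornoy's theorem \cite{De}. Thurston's method, as presented by Short and Wiest \cite{SW}, applies to mapping class groups of surfaces with boundary. A hyperbolic structure arranges the ends of the free fundamental group along a line, and the mapping classes respect this arrangement. The whole of $\Aut(F_n)$ acts on the same set of ends. It cannot be ordered, because it has torsion, but the torsion disappears in a subgroup of finite index. We show that in large rank such subgroups still cannot be ordered, and that they have no action with infinite image on the line or the circle. This is the analogue for free groups of Witte's theorem \cite{Wi} on subgroups of finite index in $\GL_n(\Z)$.

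The idea is to use an action to attach a coordinate on the line to every basis of $F_n$, in such a way that each coordinate is the average of its neighbours under Nielsen moves. Most pairs of Nielsen moves commute, and an identity of Bochner type shows that the coordinates are almost affine on the squares which these pairs span. Letting $n$ tend to infinity, we obtain a family of Hilbert seminorms which measure the differences between coordinates. The main difficulty is that these seminorms need not be invariant, since the action need not preserve a measure. We prove a vanishing criterion for invariant seminorms and apply it twice: first to a seminorm which measures the failure of invariance, and then to the Hilbert seminorm itself.

Section 1 reviews earlier work and fixes notation. Section 2 constructs the harmonic coordinates, and section 3 states the results. Section 4 contains the estimates which hold uniformly in the rank. The vanishing criterion is proved in section 5, and applied in section 6. In section 7 we return to actions on the line and the circle.

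\section{Orderable groups and automorphisms of free groups}

We begin with what is known about the problem.

\begin{definition}
A \emph{left ordering} of a group is a total order preserved by all left translations. A group is \emph{virtually left-orderable} if some subgroup of finite index has a left ordering.
\end{definition}

\begin{remarks}\label{known}
(1) A countable group has a left ordering exactly when it embeds in $\Homeo_+(\R)$. For this, and for the basic facts about rotation numbers used in section 7, see \cite{Gh}.

(2) The mapping class group of an orientable surface of genus $g$ with one boundary component is a left-orderable subgroup of $\Aut(F_{2g})$ \cite{SW}. For rigidity properties of the associated actions, see \cite{MW,BCG}. The kernel of $\Aut(F_n)\to\GL_n(\Z)$ is also left-orderable, being residually torsion-free nilpotent \cite{An}.

(3) Witte \cite{Wi} proved that $\GL_n(\Z)$ is not virtually left-orderable for $n\ge3$, and Deroin and Hurtado \cite{DH} proved the corresponding result for irreducible lattices of higher rank. The analogy with lattices \cite{BV2} suggests the same for $\Aut(F_n)$. It does not follow from Witte's theorem, since orderability does not pass to quotients. Witte's proof uses Heisenberg subgroups, whereas solvable subgroups of $\Out(F_n)$ are virtually abelian \cite{BFH}.

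(4) Bridson and Vogtmann \cite{BV} showed that for $n\ge3$ every action of the whole group $\Aut(F_n)$ on the circle has image of order at most two. Their argument depends on torsion. The earlier results on subgroups of finite index assume smoothness. Baik, Kim and Koberda \cite{BKK} excluded faithful $C^2$ actions on compact one-manifolds for $n\ge3$. By Theorem \ref{T} below and a theorem of Navas \cite{Na1}, actions on the circle of class $C^{1+\epsilon}$ with $\epsilon>1/2$ have finite image for $n\ge5$. See \cite{Na2} for a discussion of the gap between smooth and continuous actions.
\end{remarks}

The following theorem will be needed only in section 7, to dispose of actions by translations and rotations.

\begin{theorem}[\cite{KNO,KKN}]\label{T}
For $n\ge5$ the group $\Aut(F_n)$ has Kazhdan's property {\rm(T)}. In particular, its subgroups of finite index have finite abelianisation.
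\end{theorem}

\noindent{\bf Notation.} Let $F_n$ be free on $y_1,\dots,y_n$ and put $G_n=\Aut(F_n)$, so that $G_n\subset G_{n+1}$. A \emph{letter} is a nonzero integer $\alpha$. Its \emph{index} is $|\alpha|$, and we set $y_{-\alpha}=y_\alpha\inv$. Let $W_n\subset G_n$ be the finite group of signed permutations of the basis. For letters $\alpha,\beta$ with different indices, the \emph{Nielsen move} $e_{\alpha\beta}$ sends $y_\alpha$ to $y_\alpha y_\beta$ and fixes $y_i$ for $i\ne|\alpha|$. Its \emph{index set} is $\{|\alpha|,|\beta|\}$.

The set $S_n$ of Nielsen moves in $G_n$ has $4n(n-1)$ elements, and $S_n\cup W_n$ generates $G_n$. Evaluating on the basis gives the following relations.
\begin{itemize}
\item[(R1)] $e_{\alpha\beta}\inv=e_{\alpha,-\beta}$, and $we_{\alpha\beta}w\inv=e_{w\alpha,w\beta}$ for $w\in W_n$.
\item[(R2)] $e_{\alpha\beta}$ and $e_{\alpha'\beta'}$ commute if $\alpha\ne\alpha'$, $|\alpha|\ne|\beta'|$ and $|\alpha'|\ne|\beta|$.
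\item[(R3)] If $\alpha,\beta,\kappa$ have distinct indices, and $a=e_{\kappa\beta}$, $b=e_{\alpha\kappa}$, $t=e_{\alpha\beta}$, then
\[ab=bat\qquad\text{and}\qquad b\inv a=tab\inv .\]
\end{itemize}
By (R1), every coset $gW_n$ contains a product of Nielsen moves. The symbol $\avg$ denotes the uniform average over a finite set, and $\avg_s$ is the average over $s\in S_n$.

\section{Harmonic coordinates}

In this section we turn an action of a subgroup of finite index into a structure on the whole of $G_n$. The construction adapts that of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}; see also \cite{Der,DH}. They work with a random walk on the acting group itself, while ours takes place on a larger group, so we give the details.

By a \emph{coordinate} we mean an increasing bi-Lipschitz homeomorphism $x$ of $\R$ such that $x(t)-t$ is bounded.

\begin{definition}
Let $\Gamma$ have finite index in $G_n$. A \emph{harmonic family} for $\Gamma$ is a family of coordinates $(x_g)_{g\in G_n}$ such that:
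\begin{itemize}
\item[(H1)] $x_{gw}=x_g$ for all $w\in W_n$;
\item[(H2)] each function $x_g-\avg_s x_{gs}$ is constant;
\item[(H3)] for every $\gamma\in\Gamma$ there is a coordinate $\tau$ such that each function $x_{\gamma g}\circ\tau-x_g$ is constant.
\end{itemize}
\end{definition}

\begin{prop}\label{exist}
Let $\Gamma$ have finite index in the kernel of $G_n\to\GL_n(\Z/3)$, and let $\Gamma$ act on $Y=\R$ or $Y=S^1$ by orientation preserving homeomorphisms.

{\rm(a)} If $Y=\R$ and there is no global fixed point, then $\Gamma$ has a harmonic family for which all the constants in {\rm(H2)} and {\rm(H3)} are zero, and
\[\inf_{u\in\R}\ \avg_{g\in\Gamma\backslash G_n}\avg_s\ \bigl(x_{gs}x_g\inv(u)-u\bigr)^2>0 .\]

{\rm(b)} If $Y=S^1$, then $\Gamma$ has a harmonic family with $x_g(t+1)=x_g(t)+1$ and with the following property: if all the differences $x_g-x_h$ are constant, then $\Gamma$ preserves a probability measure on $S^1$.
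\end{prop}

\begin{proof}
Since $W_n$ injects into $\GL_n(\Z/3)$, the group $\Gamma$ acts freely on $G_n/W_n$. Fix representatives of the double cosets $\Gamma gW_n$. Call a family $(\nu_g)$ of Radon measures on $Y$ \emph{equivariant} if $\nu_{\gamma gw}=\gamma_*\nu_g$. We first find a nonzero equivariant family with
\begin{equation}\label{stat}
\nu_g=\avg_s\nu_{gs}.
\end{equation}
Take $t\in Y$ and $\theta\in[\frac12,1)$. Let $(\delta_g)$ be the equivariant family which is the Dirac mass at $t$ on the chosen representatives, and put
\[\nu_g=\sum_{m\ge0}\theta^m\avg_{s_1,\dots,s_m}\delta_{gs_1\cdots s_m}.\]
This family is equivariant, and $\nu_g=\delta_g+\theta\avg_s\nu_{gs}$. Hence $\nu_g\le C_g\nu_1$, with $C_g$ independent of $t$ and $\theta$. Also $\nu_1$ charges every point of $\Gamma t$. On the circle, multiply by $1-\theta$ and take a weak limit as $\theta\to1$. This gives probability measures satisfying \eqref{stat}.

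On the line, every orbit is unbounded in both directions. It therefore meets any bounded open interval $U$ which contains $0$ and its images under a finite symmetric generating set of $\Gamma$. Fix a continuous compactly supported $\chi\ge0$ with $\chi=1$ on $U$, and rescale the family so that $\int\chi\,d\nu_1=1$. The sets $\gamma U$ cover $\R$, and $\nu_1(\gamma U)=\nu_{\gamma\inv}(U)\le C_{\gamma\inv}$. So each $\nu_g$ is locally bounded, uniformly in $t$ and $\theta$. Take a vague limit as $\theta\to1$ and $t\to\infty$. The support of each $\delta_g$ leaves every compact set, so the limit satisfies \eqref{stat}. It is nonzero by the normalisation.

In the circle case we now lift the measures to periodic measures on $\R$. To allow for atoms, we work in both cases on $L=\R\times[0,1]$ with the lexicographic order, and we let homeomorphisms of $\R$ act on the first factor. Choose functions $\hat x_g\colon L\to\R$, depending only on $gW_n$, whose increment over any interval is its measure for $\nu_g\otimes\mathrm{Leb}$. The image $J_g$ of $\hat x_g$ is a nondegenerate interval. Put $d=|S_n|$. By \eqref{stat} we have $\nu_g/d\le\nu_{gs}\le d\,\nu_g$, so
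\[\hat x_{gs}=\psi_{g,s}\circ\hat x_g\]
for an increasing $d$-bi-Lipschitz bijection $\psi_{g,s}\colon J_g\to J_{gs}$, whose inverse is $\psi_{gs,s\inv}$. Define $x_g$ by $\hat x_g=x_g\circ\hat x_1$.

Suppose we know that the $x_g$ are coordinates. Then (H1) and (H2) are clear. Each $\gamma\in\Gamma$, lifted to $\R$ in the circle case, satisfies $\hat x_{\gamma g}\circ\gamma=\hat x_g+\text{const}$. Taking $g=1$ gives a coordinate $\tau$ with $\hat x_1\circ\gamma=\tau\circ\hat x_1$, and (H3) follows. In the circle case $x_g(t+1)=x_g(t)+1$, so the $x_g$ are indeed coordinates. If they differ by constants then all the $\nu_g$ are equal, and $\nu_1$ is invariant. This proves (b).

For (a), choose the $\hat x_g$ on the representatives and extend by $\hat x_{\gamma gw}\circ\gamma=\hat x_g$. Then $\psi_{g,s}$ depends only on $\Gamma g$ and $s$, and the constant $\avg_s\hat x_{gs}-\hat x_g$ depends only on $\Gamma gW_n$. On right $W_n$-invariant functions on the finite set $\Gamma\backslash G_n$, the operator $f\mapsto\avg_sf(\,\cdot\,s)-f$ is self-adjoint, and its kernel consists of the constants. By adding constants to the $\hat x_g$ we may therefore arrange that
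\[\avg_s\hat x_{gs}-\hat x_g=D\]
for a single number $D$.

If one $J_g$ is bounded below then all are, and $\avg_s\inf J_{gs}-\inf J_g=D$. Averaging over $g$ shows that $D=0$, and then $\inf J_g$ is independent of $g$. The same holds for suprema. Thus the $J_g$ have a common interior $J$, and $D=0$ unless $J=\R$.

We now use the area argument of \cite{DKNP}. For $\psi=\psi_{g,s}$ and $u\in J$ put
\[A_\psi(u)=\int_{\psi\inv(u)}^u(\psi(v)-u)\,dv .\]
Differentiation and the Lipschitz bounds give
\begin{equation}\label{area}
A_\psi'(u)=\psi(u)+\psi\inv(u)-2u,\qquad
\frac{(\psi(u)-u)^2}{2d}\le A_\psi(u)\le d\,(\psi(u)-u)^2 .
\end{equation}
The average $A$ of these functions over $g$ and $s$ is nonnegative and has derivative $2D$. So $D=0$ when $J=\R$ as well, and $A$ is constant.

If $A$ were zero, all the $\hat x_g$ would coincide and $\hat x_1$ would be $\Gamma$-invariant. For $u\in J$, the supremum of the projection of $\{\hat x_1<u\}$ to $\R$ would then be a global fixed point. Hence $A>0$. At a finite endpoint of $J$ all the displacements $\psi(u)-u$ would tend to zero, so \eqref{area} forces $J=\R$. It also shows that the displacements are bounded, so that the $x_g$ are coordinates, and that their mean square is at least $A/d$.
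\end{proof}

Next we measure how far a harmonic family is from consisting of translates of one function. Fix a nonprincipal ultrafilter on $\N$. For $f$ bounded and measurable and $u$ Lipschitz, define
\[M(f\,du)=\lim_T\frac1{2T}\int_{-T}^Tf(t)u'(t)\,dt,\]
with the limit taken along the ultrafilter. Define $M(f\,|du|)$ in the same way using $|u'|$. We shall constantly use two facts:
\begin{itemize}
\item $M(du)=0$ when $u$ is bounded;
\item these means do not change when $f$ and $u$ are both precomposed with a coordinate.
\end{itemize}
For a coordinate $x$, the functional $f\mapsto M(f\,dx)$ is positive and takes the value $1$ at $f=1$. We write $\Var_x$ and $\Cov_x$ for the associated variance and covariance.

\begin{definition}
The \emph{energy} of a harmonic family is
\[\En=\avg_{g\in\Gamma\backslash G_n}\Var_{x_g}(x_{gs}-x_g),\qquad s\in S_n .\]
\end{definition}

The terms depend only on $\Gamma g$, by (H3). The average does not depend on $s$, by (H1) and because $W_n$ acts transitively on $S_n$.

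\section{Main results}

\begin{theorem}\label{main}
There is an integer $n_0$ such that the following holds for every $n\ge n_0$ and every subgroup $\Gamma$ of finite index in $\Aut(F_n)$ or $\Out(F_n)$.

{\rm(a)} Every homomorphism $\Gamma\to\Homeo_+(\R)$ is trivial.

{\rm(b)} Every homomorphism $\Gamma\to\Homeo(S^1)$ has finite image.
\end{theorem}

Note that $n_0$ does not depend on $\Gamma$, and that $\Gamma$ need not be a congruence subgroup. By Remark \ref{known}(1), part (a) can be restated as follows.

\begin{cor}
For $n\ge n_0$, no subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ has a nontrivial left-orderable quotient. In particular, neither group is virtually left-orderable.
\end{cor}

Behind Thurston's construction is an action of a free group on a circle which is preserved, up to conjugacy, by a whole mapping class group. The next result shows that no action of this kind is preserved by a subgroup of finite index in $\Aut(F_n)$.

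\begin{cor}\label{orbit}
Let $n\ge n_0$, and let $\rho\colon F_n\to\Homeo_+(S^1)$ be a minimal action which is not conjugate to an action by rotations. Then the actions $\rho\circ g$, for $g\in\Aut(F_n)$, lie in infinitely many conjugacy classes.
\end{cor}

All of this will be deduced from the following statement, whose proof occupies sections 4 to 6.

\begin{theorem}\label{zero}
For all sufficiently large $n$, every harmonic family for a subgroup of finite index in $G_n$ has energy zero.
\end{theorem}

The proof is by contradiction, and we do not obtain a numerical value for $n_0$. Necessarily $n_0\ge4$, because $\Aut(F_3)$ has a subgroup of finite index which maps onto $\Z$ \cite{GL}. We do not know whether $n_0=4$ will do.

\section{Comparing coordinates}

In this section we prove estimates for harmonic families which are uniform in $n$ and $\Gamma$. We have no uniform Lipschitz constants, so everything rests on two integrations by parts.

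\begin{lemma}\label{holder}
If $f$ and $u$ are bounded Lipschitz functions and $\lambda>0$, then
\[|M(f\,du)|\le\tfrac32\lambda\,M(|f|^{1/2}|df|)+\lambda^{-2}M(u^2|du|).\]
For $f=v^2$ the first term on the right is $3\lambda M(v^2|dv|)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the median of the three functions $-\lambda|f|^{3/2}$, $fu$ and $\lambda|f|^{3/2}$. It is bounded and Lipschitz, so $M(d\Psi)=0$. Where $|u|\le\lambda|f|^{1/2}$ we have $\Psi=fu$, so almost everywhere on this set
\[|fu'-\Psi'|=|uf'|\le\lambda|f|^{1/2}|f'| .\]
On the complement, $|fu'|\le\lambda^{-2}u^2|u'|$ and $|\Psi'|=\frac32\lambda|f|^{1/2}|f'|$ almost everywhere. Now take means.
\end{proof}

\begin{lemma}\label{square}
Let $x_1,\dots,x_4$ be coordinates, indexed modulo $4$, and let $\ell=x_1-x_2+x_3-x_4$. Then for some constant $c$,
\[\sum_{i=1}^4\Cov_{x_i}(x_{i+1}-x_i,\;x_{i-1}-x_i)\ \ge\ \frac14\sum_{i=1}^4M\bigl((\ell-c)^2dx_i\bigr).\]
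\end{lemma}

\begin{proof}
Put $u_i=x_{i+1}-x_i$. Since $M(u_i\,du_i)=0$, the function $u_i$ has the same mean $m_i$ for $dx_i$ as for $dx_{i+1}$. The statement is unaffected by adding constants to the $x_i$, so we may assume that all the $m_i$ equal one number $m$. The left side is then $M(\omega)+4m^2$, where
\[\omega=\sum_i(x_{i+1}-x_i)(x_{i-1}-x_i)\,dx_i .\]
Write $x_1=A+a$, $x_3=A-a$, $x_2=B+b$, $x_4=B-b$, and $z=A-B=\ell/2$. The terms $i=1,3$ of $\omega$ add up to $2(z^2+a^2-b^2)\,dA+4za\,da$. The terms $i=2,4$ add up to $2(z^2+b^2-a^2)\,dB-4zb\,db$. Therefore
\[\omega=2z^2\,d(A+B)+2\,d\bigl(z(a^2-b^2)\bigr).\]
The last term is the differential of a bounded function, so $M(\omega)=\frac14\sum_iM(\ell^2dx_i)$.
\end{proof}

For the rest of the section we fix a harmonic family with $\En>0$. Let $\A_n$ be the augmentation ideal of $\R G_n$, consisting of the finite sums $\xi=\sum\xi(h)h$ with $\sum\xi(h)=0$. Let $\mathbf g$ run through representatives of $\Gamma\backslash G_n$. For $h\in G_n$ and $\xi\in\A_n$ put
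\[X_h=x_{\mathbf gh},\qquad X_\xi=\sum_h\xi(h)X_h,\qquad X_{\xi,h}=X_\xi-M(X_\xi\,dX_h).\]
The functions $X_\xi$ and $X_{\xi,h}$ are bounded and Lipschitz. For an expression $\omega$ built from the $X_{\xi,h}$ and the $dX_h$, we set $\E(\omega)=\En\inv\avg_{\mathbf g}M(\omega)$. Define
\[\|\xi\|_{h,h'}^2=\E\bigl(X_{\xi,h'}^2\,dX_h\bigr),\qquad
N(\xi)=\En\inv\avg_{\mathbf g}\ \inf_{c\in\R}M\bigl((X_\xi-c)^2|dX_\xi|\bigr).\]
By (H3), none of these quantities depends on the choice of representatives. Changing variables in $\mathbf g$, and using (H1), we obtain the following rule.

\medskip\noindent{\bf Symmetry.} \emph{These quantities are unchanged if all the elements of $G_n$ and $\A_n$ which occur are multiplied on the left by the same element of $G_n$. They are also unchanged if any one group element is multiplied on the right by an element of $W_n$.}

\medskip
Each $\|\cdot\|_{h,h'}$ is a Hilbert seminorm on $\A_n$. We abbreviate $\|\cdot\|_{1,1}$ to $\|\cdot\|$, and write $\langle\cdot,\cdot\rangle$ for its inner product. It is invariant under multiplication by $W_n$ on either side, and $\|s-1\|=1$ for $s\in S_n$. Since the mean minimises the mean square deviation,
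\begin{equation}\label{var}
\|\xi\|_{h,h}\le\|\xi\|_{h,h'}.
\end{equation}
Let $\xi^-(h)=\max(-\xi(h),0)$. Then $|dX_\xi|\le dX_\xi+2\sum_h\xi^-(h)\,dX_h$, and $M(X_{\xi,h'}^2\,dX_\xi)=0$. Hence
\begin{equation}\label{own}
N(\xi)\le\E\bigl(X_{\xi,h'}^2|dX_\xi|\bigr)\le2\sum_h\xi^-(h)\,\|\xi\|_{h,h'}^2 .
\end{equation}

\begin{lemma}\label{bounded}
Fix $m$, and fix $\xi\in\A_m$ and $h,h'\in G_m$. Then $\|\xi\|_{h,h'}$ and $N(\xi)$ are bounded independently of $n\ge m$, of $\Gamma$, and of the harmonic family.
\end{lemma}

\begin{proof}
For $a\in G_n$ and $s\in S_n$ let $v_{a,s}=X_{a(s-1),a}$. Then $\E(v_{a,s}^2\,dX_a)=1$, and $\E(v_{a,s}^2|dv_{a,s}|)\le2$ by \eqref{own}. Lemma \ref{holder}, with $f=v_{a,s}^2$, $u=v_{b,s'}$ and $\lambda=1$, gives
\[\bigl|\E(v_{a,s}^2\,dX_{bs'})-\E(v_{a,s}^2\,dX_b)\bigr|\le8 .\]
Thus $\E(v_{a,s}^2\,dX_h)\le1+8k$ if $a\inv hW_n$ contains a product of $k$ Nielsen moves.

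Write $\xi$ as a linear combination of elements $a(s-1)$ and $a(w-1)$, with $a\in G_m$, $s\in S_m$ and $w\in W_m$. Let $v$ be the corresponding combination of the $v_{a,s}$. It differs from $X_\xi$ by a constant, so $X_{\xi,h'}=v-M(v\,dX_{h'})$ and
\[\|\xi\|_{h,h'}\le\E(v^2dX_h)^{1/2}+\E(v^2dX_{h'})^{1/2}.\]
The right side is bounded as required. The bound on $N(\xi)$ follows from \eqref{own}.
\end{proof}

Let $\Delta_{ij}$ be the sum of the elements $s-1$ over the eight Nielsen moves $s$ with index set $\{i,j\}$, and put
\[\sigma_m=\frac1m\sum_{j=2}^{m+1}\Delta_{1j}.\]
In the next proof, the splitting of the square of the Laplacian according to how index sets overlap is taken from Kaluba, Kielak and Nowak \cite{KKN}.

\begin{lemma}\label{flat}
Let $n\ge4$.

{\rm(a)} If $a,b\in S_n$ have disjoint index sets and $\xi=(a-1)(b-1)$, then $\|\xi\|^2$ and $N(\xi)$ are at most $\dfrac{16(4n-6)}{(n-2)(n-3)}$.

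{\rm(b)} If $m<n$, then $\|\sigma_m\|^2\le64/m$ and $N(\sigma_m)\le1024/m$.
\end{lemma}

\begin{proof}
The group $W_n$ is transitive on pairs $(a,b)$ as in (a), so $\epsilon=\langle a-1,b-1\rangle$ is the same for all such pairs. Apply Lemma \ref{square} to $X_1,X_a,X_{ab},X_b$, for which $\ell=X_\xi$. Average over $\mathbf g$ and divide by $\En$. By symmetry each of the four corners contributes $\epsilon$, so
\[\En\inv\avg_{\mathbf g}\ \inf_cM\bigl((X_\xi-c)^2\,d(X_1+X_a+X_{ab}+X_b)\bigr)\le16\epsilon .\]
In particular $\epsilon\ge0$, and both $\|\xi\|^2$ and $N(\xi)$ are at most $16\epsilon$.

By (H2), the element $\sum_s(s-1)=\sum_{i<j}\Delta_{ij}$ has seminorm zero. Take its inner product with $a-1$. There are $4(n-2)(n-3)$ terms equal to $\epsilon$, and each of the other $16n-24$ terms is at least $-1$. This proves (a).

Taking the inner product with $\Delta_{12}$ instead, we get
\[0=\|\Delta_{12}\|^2+2(n-2)\langle\Delta_{12},\Delta_{13}\rangle+64\tbinom{n-2}2\epsilon .\]
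Hence $\langle\Delta_{1j},\Delta_{1k}\rangle\le0$ for $j\ne k$, and so $\|\sigma_m\|^2\le\|\Delta_{12}\|^2/m\le64/m$. The only negative coefficient of $\sigma_m$ is $-8$, at the identity. Thus \eqref{own} gives $N(\sigma_m)\le16\|\sigma_m\|^2$.
\end{proof}

\section{When must an invariant seminorm vanish?}

This section is independent of the preceding three. Put $G=\bigcup G_n$, $W=\bigcup W_n$ and $\A=\bigcup\A_n$. For a finite set $I$ of indices, let $G_I\subset G$ be the automorphism group of the free group on $\{y_i:i\in I\}$, acting trivially on the other generators. Let $G^I$ be the union of the groups $G_K$ with $K\cap I=\emptyset$, and let $W^I=W\cap G^I$. We write $I\cup i$ for $I\cup\{i\}$.

\begin{prop}\label{vanish}
Let $p$ be a seminorm on $\A$ which is invariant under left multiplication by $G$. Suppose that the following conditions hold.
\begin{itemize}
\item[\rm(A1)] $p(w-1)=0$ for $w\in W$.
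\item[\rm(A2)] $p((a-1)(b-1))=0$ for Nielsen moves $a,b$ with disjoint index sets.
\item[\rm(A3)] $p(\sigma_m)\to0$ as $m\to\infty$.
\item[\rm(A4)] If $I,K$ are disjoint finite sets and $\xi\in\A$ is supported in $G_{I\cup K}$, then
\[p\Bigl(\frac1m\sum_{k=1}^m(w_k-w_{m+k})\xi\Bigr)\to0\quad\text{as }m\to\infty,\]
uniformly over $w_1,\dots,w_{2m}\in W^I$ for which the sets $w_kK$ are pairwise disjoint.
\item[\rm(A5)] $p=\sup_{\varphi\in\Phi}|\varphi|$ for a set $\Phi$ of linear functionals, each of which has the following property. There is a finite set $J$ such that $\varphi$ is invariant under left multiplication by $W^J$. Moreover, for every index $i$, every sequence $j_1,j_2,\dots$ of distinct indices outside $J\cup i$, and every $\xi\in\A$, the transpositions $\tau_k=(i\ j_k)$ satisfy
\[\sup_{g\in G}\Bigl|\frac1m\sum_{k=1}^m\varphi\bigl((\tau_k-\tau_{m+k})g\xi\bigr)\Bigr|\to0\quad\text{as }m\to\infty .\]
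\end{itemize}
Then $p=0$.
\end{prop}

The proof uses projections which forget all but finitely many indices. This is a form of Olshanski's semigroup method \cite{Ol}, which Neretin \cite{Ne} applied to automorphisms of free groups. Nitsche \cite{Ni} studies property (T) for $\Aut(F_n)$ through harmonic cocycles, and we believe that the idea of letting $n$ tend to infinity in such an argument is also his. Those works concern Hilbert spaces. Here (A4) takes the place of the mean ergodic theorem, and (A5) takes the place of adjoints.

Let $B$ be the Banach space obtained by completing $\A/\{p=0\}$, and denote its norm again by $p$. The group $G$ acts on $B$ by linear isometries. The class $c(g)$ of $g-1$ satisfies $c(gh)=c(g)+gc(h)$, and $c$ vanishes on $W$. The functionals in $\Phi$ extend to $B$ and separate its points. By density, the limit in (A5) is zero for every vector of $B$ in place of $\xi$.

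Let $B_I$ be the subspace fixed by $G^I$. It is invariant under $G_I$, and it increases with $I$. We claim that
\[c(g)\in B_I\qquad\text{for }g\in G_I.\]
It suffices to check this for a generator $a$ of $G_I$, against a generator $b$ of $G^I$, where each generator is a Nielsen move or a signed permutation. In that case $(b-1)c(a)=(a-1)c(b)$, and this is zero by (A1) or (A2).

Let $v\in B_{I\cup K}$, with $K\cap I=\emptyset$. An \emph{$m$-average of $v$ over $I$} is a vector $\frac1m\sum_{k=1}^mw_kv$, where $w_k\in W^I$ and the \emph{blocks} $w_kK$ are pairwise disjoint. Note that $w_kv$ depends only on the action of $w_k$ on the letters of $K$.

\begin{lemma}\label{proj}
As $m\to\infty$, the $m$-averages of $v$ over $I$ converge, uniformly in all choices, to a vector $P_Iv$. The map $P_I$ is a linear projection of $\bigcup_JB_J$ onto $B_I$ of norm at most one, and:

{\rm(a)} $P_Iv=P_{I\cap J}v$ for $v\in B_J$;

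{\rm(b)} $P_Ig=gP_I$ for $g\in G_I$, and $wP_I=P_{wI}w$ for $w\in W$;

{\rm(c)} $P_Ib=P_I$ for $b\in G^I$, and $P_IP_J=P_I$ for $I\subset J$.
\end{lemma}

\begin{proof}
Approximate $v$ by the class of an element $\xi\in\A$, supported in $G_{I\cup K'}$ for some $K'\supset K$ disjoint from $I$. Given $w_1,\dots,w_{2m}$ with disjoint blocks, we can alter them outside $K$ so that the sets $w_kK'$ are disjoint too. By (A4), two $m$-averages of $v$ which use disjoint blocks therefore differ by at most some $\epsilon_m$, where $\epsilon_m\to0$.

An $mm'$-average is both a mean of $m$-averages and a mean of $m'$-averages. Comparing with one which uses fresh blocks, we see that any $m$-average and any $m'$-average differ by at most $\epsilon_m+\epsilon_{m'}$. So the limit exists. It does not depend on $K$, since enlarging $K$ only restricts the choices.

We have $w_kv\in B_{I\cup w_kK}$. So a given element of $G^I$ fixes all but boundedly many terms of an $m$-average, and $P_Iv\in B_I$. The remaining assertions, up to and including (b), are immediate from the definition.

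For (c), enlarge $K$ so that $b\in G_K$, and put $b_k=w_kbw_k\inv$. These elements commute, and $b_l$ fixes $w_kv$ for $l\ne k$. Hence
\[\frac1m\sum_kw_kbv=b_1\cdots b_m\Bigl(\frac1m\sum_kw_kv\Bigr).\]
The product $b_1\cdots b_m$ is an isometry which fixes $P_Iv$, so the right side tends to $P_Iv$. The last assertion follows, because $P_Jv$ is a limit of means of vectors $wv$ with $w\in W^J\subset G^I$.
\end{proof}

\begin{lemma}\label{orth}
Let $e=e_{\alpha\beta}$, $i=|\alpha|$ and $j=|\beta|$, and let $I$ be a finite set containing neither $i$ nor $j$.

{\rm(a)} If $v\in B_{I\cup i}$, then $P_{I\cup j}\,ev=P_Iv$.

{\rm(b)} If $v\in B_{I\cup j}$, then $P_{I\cup i}\,ev=P_Iv$.
\end{lemma}

\begin{proof}
Choose distinct indices $j_1,j_2,\dots$ outside $I\cup\{i,j\}$, and put
\[\tau_k=(i\ j_k),\qquad e_k=\tau_ke\tau_k,\qquad g_m=e_1\cdots e_m .\]
The move $e_k$ has index set $\{j_k,j\}$. By (R2), the $e_k$ commute with each other and with $e$. Also $g_m\in G^{I\cup i}$.

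(a) For $l\ne k$, the move $e_l$ fixes $\tau_kv\in B_{I\cup j_k}$. Hence
\[\frac1m\sum_{k=1}^m\tau_kev=g_m\Bigl(\frac1m\sum_{k=1}^m\tau_kv\Bigr).\]
The left side tends to $P_{I\cup j}\,ev$. The right side tends to $P_Iv$, because $g_m$ is an isometry which fixes $P_Iv$.

(b) It suffices to show that each $\varphi\in\Phi$ takes the same value on the two sides. By Lemma \ref{proj}, neither side changes if we replace $(e,v)$ by $(wew\inv,wv)$ with $w\in W^{I\cup i}$, or if we enlarge $I$ by indices other than $i$ and $j$. So we may assume, before choosing the $j_k$, that the set $J$ of (A5) lies in $I\cup i$. Then $\varphi=\varphi\circ P_{I\cup i}$, and $\varphi$ is $G^{I\cup i}$-invariant by Lemma \ref{proj}(c).

Every $\tau_k$ fixes $v$. For $k\le m$ we therefore have $\tau_kg_mv=(\prod_{l\ne k}e_l)\,ev$, and $\varphi(\tau_kg_mv)=\varphi(ev)$. For $k>m$ we have $\tau_kg_mv=g_mv$, and $\varphi(\tau_kg_mv)=\varphi(v)$. Now (A5) gives $\varphi(ev)=\varphi(v)$. Hence
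\[\varphi(P_{I\cup i}\,ev)=\varphi(P_{I\cup i}\,v)=\varphi(P_Iv).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
We must show that $c$ vanishes on Nielsen moves. Write $P_\alpha$ and $B_\alpha$ for $P_{\{|\alpha|\}}$ and $B_{\{|\alpha|\}}$. Define vectors in $B_\alpha$, and operators on $B_\alpha$ of norm at most one, by
\[r_\alpha=P_\alpha c(e_{\alpha\beta}),\quad q_\alpha=P_\alpha c(e_{\beta\alpha}),\qquad
R_\alpha=P_\alpha e_{\alpha\beta},\quad Q_\alpha=P_\alpha e_{\beta\alpha}.\]
They do not depend on the choice of the letter $\beta$, since $P_\alpha w=P_\alpha$ for $w\in W^{\{|\alpha|\}}$.

\emph{Step 1: a formula for $c$.} By Lemma \ref{proj}(c), the map $P_\emptyset c$ is a homomorphism from $G$ to the additive group of $B$. It vanishes on $W$, and every Nielsen move is conjugate to its inverse, so $P_\emptyset c=0$. In particular $P_\emptyset r_\alpha=P_\emptyset q_\alpha=0$.

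With $a,b,t$ as in (R3), the relation $b\inv a=tab\inv$ gives
\[c(b\inv)+b\inv c(a)=c(t)+tc(a)+tac(b\inv).\]
Apply $P=P_{\{|\alpha|,|\beta|\}}$, which commutes with $t$ and fixes $c(t)$. By Lemma \ref{proj}(a), $Pc(b\inv)=r_\alpha$ and $Pc(a)=q_\beta$. By Lemma \ref{orth}(a), $Pac(b\inv)=r_\alpha$. By Lemma \ref{orth}(b), $Pb\inv c(a)=q_\beta$. Therefore
\begin{equation}\label{formula}
c(e_{\alpha\beta})=(1-e_{\alpha\beta})(r_\alpha+q_\beta).
\end{equation}
Now apply $P_\alpha$ to \eqref{formula}. By Lemmas \ref{proj}(a) and \ref{orth}(b), both $P_\alpha q_\beta$ and $P_\alpha e_{\alpha\beta}q_\beta$ equal $P_\emptyset q_\beta=0$. So $r_\alpha=r_\alpha-R_\alpha r_\alpha$. Applying $P_\beta$ and using Lemma \ref{orth}(a) gives $q_\beta=q_\beta-Q_\beta q_\beta$ in the same way. Thus, for every letter $\alpha$,
\begin{equation}\label{kill}
R_\alpha r_\alpha=0,\qquad Q_\alpha q_\alpha=0 .
\end{equation}

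\emph{Step 2: commutation relations.} For $g\in G$ let $T_g$ be the affine map $v\mapsto P_1(gv+c(g))$ of $B_1$. Suppose that $g\in G_I$ and $h\in G_J$, with $I\cap J=\{1\}$. For $u\in B_J$ we have
\[P_1gu=P_1P_Igu=P_1gP_Iu=P_1gP_1u .\]
Taking $u=hv+c(h)$ shows that $T_{gh}=T_gT_h$. Moreover, for $t\in G^{\{1\}}$ we have $T_{tg}=T_g$, because $P_1t=P_1$ and $P_1c(t)=P_\emptyset c(t)=0$. The map $T_{gt}$ has the same linear part as $T_g$.

Let $\kappa=\pm1$. The map $T_{e_{\kappa\beta}}$ is $v\mapsto R_\kappa v+r_\kappa$, and the map $T_{e_{\alpha\kappa}}$ is $v\mapsto Q_\kappa v+q_\kappa$. We now read off four identities:
\begin{align}
Q_1Q_{-1}&=Q_{-1}Q_1 &&\text{since $e_{2,1}$ and $e_{3,-1}$ commute,}\label{c1}\\
r_1+R_1r_{-1}&=r_{-1}+R_{-1}r_1 &&\text{since $e_{1,2}$ and $e_{-1,3}$ commute,}\label{c2}\\
R_\kappa Q_\kappa&=Q_\kappa R_\kappa &&\text{since $ab=bat$ in (R3),}\label{c3}\\
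(1-Q_{-\kappa})r_\kappa&=(1-R_\kappa)q_{-\kappa} &&\text{since $b\inv a=tab\inv$ in (R3).}\label{c4}
\end{align}

\emph{Step 3: $q_1=q_{-1}$.} Let $t=e_{2,1}$. By \eqref{formula}, $c(t\inv)=-t\inv c(t)=(1-t\inv)(r_2+q_1)$. Since $t\inv=e_{2,-1}$, the same formula also gives $c(t\inv)=(1-t\inv)(r_2+q_{-1})$. So $q_1-q_{-1}$ is fixed by $t^{\pm1}$, and hence by $Q_{\pm1}$. But $Q_1Q_{-1}$ annihilates it, by \eqref{kill} and \eqref{c1}. Thus $q_1=q_{-1}$. Call this vector $q$; it satisfies $Q_{\pm1}q=0$.

\emph{Step 4: conclusion.} The class of $\sigma_m$ is an $m$-average over $\{1\}$ of the class of $\Delta_{12}$. So (A3) says that $P_1$ annihilates the latter, which means that
\begin{equation}\label{harm}
r_1+r_{-1}+2q=0 .
\end{equation}
The operator $(1-Q_1)(1-Q_{-1})$ fixes $q$. By \eqref{c1}, \eqref{c4} and \eqref{c3}, it sends $r_\kappa$ to $(1-Q_\kappa)(1-R_\kappa)q=(1-R_\kappa)q$. Applying it to \eqref{harm}, we find
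\[4q=R_1q+R_{-1}q .\]
The right side has norm at most $2p(q)$, so $q=0$. Now $r_{-1}=-r_1$ by \eqref{harm}, and so $R_1r_{-1}=R_{-1}r_1=0$ by \eqref{kill}. Then \eqref{c2} gives $r_1=r_{-1}$, and hence $r_1=0$. By symmetry under $W$, all the $r_\alpha$ and $q_\beta$ vanish, and \eqref{formula} shows that $c=0$.
\end{proof}

\section{Letting the rank tend to infinity}

In this section we prove Theorem \ref{zero}. Suppose that for infinitely many $n$ there is a subgroup of finite index in $G_n$ which has a harmonic family of positive energy. Choose one for each such $n$, and fix a nonprincipal ultrafilter on this set of ranks.

From now on $\E$, $\|\cdot\|_{h,h'}$ and $N$ denote the limits along this ultrafilter of the quantities of section 4. They are defined for all $\xi\in\A$ and $h,h'\in G$, and they are finite by Lemma \ref{bounded}. The symmetry rule and the inequalities \eqref{var} and \eqref{own} still hold, as does the Cauchy--Schwarz inequality for $\E$. We have $\|s-1\|=1$ for every Nielsen move $s$.

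We need two averaging lemmas, corresponding to (A4) and (A5).

\begin{lemma}\label{primal}
Let $\xi$ and $w_1,\dots,w_{2m}$ be as in {\rm(A4)}, and put $\zeta=\frac1m\sum_{k=1}^m(w_k-w_{m+k})\xi$. Then $\|\zeta\|^2$ and $N(\zeta)$ are at most $C/m$, where $C$ depends only on $\xi$, $I$ and $K$.
\end{lemma}

\begin{proof}
Let $h$ be either $1$ or an element $w_lh_0$ with $h_0$ in the support of $\xi$. By symmetry, $\|w_k\xi\|_{h,1}$ depends only on $h_0$ and on whether $k=l$. So it is bounded by a constant $C_1$.

Put $\zeta_k=(w_k-w_{m+k})\xi$ for $k\le m$. Suppose that $l\notin\{k,m+k\}$. Let $w\in W^I$ exchange the restrictions of $w_k$ and $w_{m+k}$ to $K$, and fix all letters outside these two blocks. Then $w$ fixes $hW$, so it preserves $\|\cdot\|_{h,1}$. Modulo elements of seminorm zero, it changes the sign of $\zeta_k$ and fixes every other $\zeta_{k'}$. So $\zeta_k$ is orthogonal to the others. This applies to all but at most one value of $k$, and therefore
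\[\|\zeta\|_{h,1}\le2C_1(\sqrt m+1)/m .\]
Taking $h=1$ bounds $\|\zeta\|$. The bound on $N(\zeta)$ follows from \eqref{own}, since $\sum_h\zeta^-(h)\le\sum_h|\xi(h)|$.
\end{proof}

For $\eta\in\A$ and $h'\in G$, define a linear functional on $\A$ by
\[\varphi_{\eta,h'}(\xi)=\E\bigl(X_{\eta,h'}^2\,dX_\xi\bigr)=\sum_h\xi(h)\,\|\eta\|_{h,h'}^2 .\]
It measures how $\|\eta\|_{h,h'}$ depends on $h$. By symmetry, $\varphi_{g\eta,gh'}(g\xi)=\varphi_{\eta,h'}(\xi)$. Apply Lemma \ref{holder} with $u=X_\xi-c$, choosing the best constant $c$ for each $\mathbf g$. For every $\lambda>0$ we get
\begin{equation}\label{phi}
|\varphi_{\eta,h'}(\xi)|\le3\lambda\,\E\bigl(X_{\eta,h'}^2|dX_\eta|\bigr)+\lambda^{-2}N(\xi).
\end{equation}

\begin{lemma}\label{dual}
Each functional $\varphi=\varphi_{\eta,h'}$ has the property required in {\rm(A5)}.
\end{lemma}

\begin{proof}
Choose $J$ so that $G_J$ contains $h'$ and the support of $\eta$. By symmetry, $\varphi$ is $W^J$-invariant. Let $i$, $j_k$ and $\tau_k$ be as in (A5), and put
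\[v_k=X_{\tau_k\eta,\tau_kh'},\qquad f=\frac1m\sum_{k=1}^m(v_k^2-v_{m+k}^2).\]
The sum to be estimated is $\E(f\,dX_{g\xi})$. Since $N(g\xi)=N(\xi)$, Lemma \ref{holder} bounds its absolute value by
\[\tfrac32\lambda\,\E(|f|^{1/2}|df|)+\lambda^{-2}N(\xi),\]
for every $g$ and $\lambda$. It therefore suffices to prove that $\E(|f|^{1/2}|df|)\to0$ as $m\to\infty$.

Permutations of the indices $j_k$ permute the $v_k$. Those which preserve $|f|$ act transitively on $v_1,\dots,v_{2m}$. Since $|df|\le\frac2m\sum_{k\le2m}|v_k||dv_k|$, symmetry gives
\[\E(|f|^{1/2}|df|)\le4\,\E(|f|^{1/2}|v_1||dv_1|)\le4\,\E'(|f|^{1/2}|v_1|),\]
where $\E'(F)=\sum_h|\eta(h)|\,\E(F\,dX_{\tau_1h})$. The positive functional $\E'$ is invariant under permutations of $v_2,v_3,\dots$. In particular $\E'(v_k^2)\le C$ for a constant $C$ independent of $k$.

For $a\ge1$, let $f_a$ be obtained from $f$ by replacing each $v_k^2$ with $\min(v_k^2,av_1^2)$. The function $\theta(a)=\E'(\min(v_2^2,av_1^2))$ is nondecreasing, with a limit $\theta(\infty)\le C$. For $b>a$ we have
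\[|f|^{1/2}\le|f_a|^{1/2}+|f_b-f_a|^{1/2}+|f-f_b|^{1/2},\]
and we treat the three terms in turn.

First, $f_a=\frac1m\sum_{k\le m}d_k$ with $|d_k|\le av_1^2$. For $k\ge2$, exchanging $v_k$ and $v_{m+k}$ changes the sign of $d_k$ alone. Averaging over all these changes of sign gives
\[\E'(|f_a|)\le\frac1m\,\E'\Bigl(\bigl({\textstyle\sum_k}d_k^2\bigr)^{1/2}\Bigr)\le\frac{aC}{\sqrt m}.\]
Secondly, the triangle inequality gives $\E'(|f_b-f_a|)\le2(\theta(\infty)-\theta(a))$. Thirdly, put $\Sigma=\sum_{k\le2m}v_k^2$. Then $|f-f_b|\le\Sigma/m$, and $f=f_b$ unless $v_1^2\le\Sigma/b$. So
\[\E'(|f-f_b|^{1/2}|v_1|)\le\frac{\E'(\Sigma)}{\sqrt{mb}},\]
which tends to zero as $b\to\infty$ with $m$ fixed. Using Cauchy--Schwarz on the first two terms, we conclude that
\[\E'(|f|^{1/2}|v_1|)\le C\sqrt a\;m^{-1/4}+\sqrt{2C(\theta(\infty)-\theta(a))}.\]
Now let $m\to\infty$, and then $a\to\infty$.
\end{proof}

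\begin{proof}[Proof of Theorem \ref{zero}]
Fix $\eta\in\A$ and $h'\in G$, and define
\[p(\xi)=\sup_{g\in G}|\varphi_{g\eta,gh'}(\xi)|=\sup_{g\in G}|\varphi_{\eta,h'}(g\inv\xi)| .\]
Since $N$ is left-invariant, optimising $\lambda$ in \eqref{phi} gives $p(\xi)\le C\,N(\xi)^{1/3}$, with $C$ independent of $\xi$. So $p$ is a finite left-invariant seminorm. It satisfies (A1) by (H1), it satisfies (A2) and (A3) by Lemma \ref{flat}, and it satisfies (A4) and (A5) by Lemmas \ref{primal} and \ref{dual}. By Proposition \ref{vanish}, $p=0$.

In particular $\varphi_{\eta,h'}(h-h')=0$. Thus $\|\eta\|_{h,h'}=\|\eta\|_{h',h'}$ for all $\eta$, $h$ and $h'$. By \eqref{var}, it follows that $\|\eta\|_{h,h}\le\|\eta\|_{h',h'}$ for all $h$ and $h'$, so $\|\eta\|_{h,h}$ is independent of $h$. Consequently
\[\|g\eta\|=\|\eta\|_{g\inv,g\inv}=\|\eta\|\qquad\text{for all }g\in G .\]

We may therefore apply Proposition \ref{vanish} a second time, to the seminorm $\|\cdot\|$. Conditions (A1) to (A4) again follow from (H1) and Lemmas \ref{flat} and \ref{primal}. For (A5), take the functionals $\langle\eta,\cdot\rangle$ with $\eta\in\A$ and $\|\eta\|\le1$. If $\eta$ is supported in $G_J$, this functional is $W^J$-invariant, and
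\[\Bigl|\frac1m\sum_{k=1}^m\bigl\langle\eta,(\tau_k-\tau_{m+k})g\xi\bigr\rangle\Bigr|
\le\Bigl\|\frac1m\sum_{k=1}^m(\tau_k-\tau_{m+k})\eta\Bigr\|\;\|\xi\| .\]
The right side tends to zero by Lemma \ref{primal}, with $I=J\setminus\{i\}$ and $K=\{i\}$. So $\|\cdot\|$ vanishes identically. This contradicts $\|s-1\|=1$.
\end{proof}

\section{Actions on the line and the circle}

In this last section we deduce the results of section 3. Choose $n_0\ge5$ so that the conclusion of Theorem \ref{zero} holds for all $n\ge n_0$. A subgroup of finite index in $\Out(F_n)$ is a quotient of one in $\Aut(F_n)$, so in Theorem \ref{main} we may assume that $\Gamma\subset G_n$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Suppose that $\Gamma$ acts nontrivially. After restricting to a component of the complement of the global fixed set, we may assume that there is no global fixed point. A finite orbit on the line is a fixed point, so this remains true when we replace $\Gamma$ by its intersection with the kernel of $G_n\to\GL_n(\Z/3)$. Let $(x_g)$ be the harmonic family of Proposition \ref{exist}(a), and put $m(g,s)=M((x_{gs}-x_g)\,dx_g)$.

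The constants in (H2) and (H3) are zero, so $\avg_sm(g,s)=0$, and $m(\gamma g,s)=m(g,s)$ for $\gamma\in\Gamma$. By Theorem \ref{zero}, every variance $\Var_{x_g}(x_{gs}-x_g)$ is zero. The lower bound in Proposition \ref{exist}(a) then shows that $m$ is not identically zero.

On the other hand, each $x_g$ is bi-Lipschitz. So the vanishing of the variance gives $M((x_{gs}-x_g-m(g,s))^2dt)=0$. Hence
\[m(g,s)=\mu(gs)-\mu(g),\qquad\text{where }\mu(g)=M((x_g-x_1)\,dt).\]
The function $\mu$ is right $W_n$-invariant. It follows that $\mu(\gamma g)-\mu(g)$ is independent of $g$, and defines a homomorphism $\Gamma\to\R$. This homomorphism is zero by Theorem \ref{T}. Thus $\mu$ descends to the finite set $\Gamma\backslash G_n/W_n$, and satisfies $\mu(g)=\avg_s\mu(gs)$. By the maximum principle it is constant. So $m=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Passing to a subgroup of finite index, we may assume that Proposition \ref{exist}(b) applies. Each difference $x_{gs}-x_g$ is continuous and periodic, and has variance zero by Theorem \ref{zero}. It is therefore constant, and $\Gamma$ preserves a probability measure $\nu$.

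The rotation number is then a homomorphism $\Gamma\to\R/\Z$. By Theorem \ref{T}, its kernel $\Gamma_0$ has finite index. Each element of $\Gamma_0$ has a fixed point and preserves $\nu$, so it fixes the support of $\nu$ pointwise. Removing a point of this support, we obtain an orientation preserving action of $\Gamma_0$ on a line. It is trivial by part (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{orbit}]
It is enough to consider conjugacy in $\Homeo_+(S^1)$, which has index two in $\Homeo(S^1)$. Let $Z$ be the centraliser of $\rho(F_n)$ in this group. By minimality, $Z$ acts freely. So by H\"older's theorem it is abelian, and the rotation number embeds it in $\R/\Z$. If $Z$ were infinite it would have a unique invariant probability measure. The minimal action $\rho$ would preserve this measure, and so would be conjugate to an action by rotations. Hence $Z$ is finite, and $S^1/Z$ is a circle.

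Let $\Gamma\subset\Aut(F_n)$ be the stabiliser of the conjugacy class of $\rho$. For $g\in\Gamma$, the homeomorphism which conjugates $\rho$ to $\rho\circ g$ normalises $Z$, and is unique modulo $Z$. This defines an action of $\Gamma$ on $S^1/Z$. The inner automorphisms act through $\rho$, so the image is infinite. By Theorem \ref{main}(b), $\Gamma$ has infinite index.
\end{proof}

\end{document}
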